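# Contact of a strained film with its substrate in three dimensions: zero contact angle and reduction to the obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** An elastic film, strained by a lattice mismatch, rests on a rigid plane. Its shape minimises the sum of its elastic energy and the area of its free surface. We ask at which angle, and along what kind of curve, this surface reaches the plane.

In plane elasticity the angle is zero, by a theorem of Fonseca, Fusco, Leoni and Morini. In three dimensions, minimisers are known to exist in a class that allows vertical walls and cracks, and the angle has remained undetermined.

We prove that it is zero, for every elasticity tensor, outside a closed set of zero length. Near the remaining contact points the profile is $C^{1,1}$ and solves the classical obstacle problem with a positive Hölder right-hand side. The contact line inherits the regularity theory of that problem.

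## 1 Introduction

### 1.1 Model and question

Let $\mathbb T=\mathbb R^2/L\mathbb Z^2$ with $L\ge1$, and write $X=(x,y)\in\mathbb T\times\mathbb R$. The substrate is $\{y\le0\}$. A *profile* is a Lipschitz function $h\ge0$ on $\mathbb T$. We denote its graph by $\Gamma_h$, its subgraph by $S_h=\{y<h(x)\}$, and the film by $\Omega_h=S_h\cap\{y>0\}$.

Let $W(E)=\frac12\mathbb CE:E$ be a positive definite quadratic form on symmetric $3\times3$ matrices. A flat film has a constant strain $E^*\neq0$. Its horizontal block is imposed by the mismatch, and its other entries by
$$\sigma^*e_3=0,\qquad \sigma^*:=\mathbb CE^*.$$
Set $W^*=W(E^*)$. We measure the displacement $v$ from that of the flat film and write $e(v)$ for its symmetric gradient. The elastic and total energies are
$$\mathcal E(h)=\min\Big\{\int_{\Omega_h}W(E^*+e(v)):\ v\in H^1(S_h;\mathbb R^3),\ v=0\text{ for }y<0\Big\},$$
$$F(h)=\mathcal E(h)+\int_{\mathbb T}A(\nabla h),\qquad A(p)=\sqrt{1+|p|^2}.$$
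For $V>0$ let
$$I(V)=\inf\Big\{F(h):\ h\text{ a profile},\ \int_{\mathbb T}h=V\Big\}.\tag{1.1}$$

An *equilibrium profile* is an $L^1$ limit of a minimising sequence. It exists by compactness in $BV$, and a priori it may be discontinuous. Its *contact set* is the closed set
$$Z=\{x:\ \operatorname{ess\,inf}_{B_r(x)}h=0\text{ for all }r>0\},$$
and $\partial Z$ is the *contact line*. The question is how the film leaves the substrate along $\partial Z$.

### 1.2 Motivation of the model, possible extensions

Problem (1.1) is the standard model of epitaxial growth in the wetting regime. In two dimensions it was relaxed by Bonnetier and Chambolle [BC]. Fonseca, Fusco, Leoni and Morini [FFLM] proved the zero contact angle condition there, away from finitely many cusps and cuts. See [FM], [BGZ] for rigid substrates, and [DP] for the Young–Dupré law. The contact angle analysis of [FFLM], [DP] rests on the corner singularities of plane elasticity.

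In three dimensions, relaxation and existence are due to Chambolle and Solci [CS] for energies that control the full gradient, and to Crismale and Friedrich [CF] in linear elasticity. The stability of smooth equilibria is studied in [B]. As noted in [CF], the analysis of regularity has mostly been confined to the plane, and we know of no published result on the contact angle or the contact line in three dimensions. The theory of Griffith cracks [LL], [L] does not apply directly, because the graph constraint forbids opening or closing a crack inside a small ball.

Our approach comes from Caffarelli, Roquejoffre and Tomasetti [CRT], who study a one-phase free boundary touching a plane that carries its own diffusion. They rescale the thin layer between the two at its own thickness and compare it with the planar solution. The flux it sends to the plane turns out to be positive and Hölder continuous, so the trace solves an obstacle problem.

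Here the thin layer is the film, the planar solution is the flat film, and the flux is the elastic energy density on the free surface. In [CRT], moving planes give a Lipschitz geometry from the start. We have no such tool, and most of the work goes into replacing it.

We also borrow the volume penalisation of [FFLM], a translation estimate in the style of Savaré [S], and the double counting of collapsed voids from [BCS], [CF]. Lemma 4.3 adapts the density argument of De Giorgi, Carriero and Leaci [DCL]. Lemma 4.4 uses barriers for almost minimisers, as De Silva and Savin do [DS].

We do not know whether the exceptional set $\Sigma$ below can be nonempty. Deformable substrates are not treated.

### 1.3 Main results

We write $B_r(x)$ for discs, $\mathbf B_r(X)$ for balls of $\mathbb R^3$, and $Q_r(X_0)=B_r(x_0)\times(y_0-r,y_0+r)$. Unless stated otherwise, constants depend only on $\mathbb C$ and $E^*$. Let $h$ be any equilibrium profile.

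**Theorem 1.1.** *There is a closed set $\Sigma\subset Z$ with $\mathcal H^1(\Sigma)=0$, and an open set $U$ with $U\cap Z=Z\setminus\Sigma$, such that $h\in C^{1,1}_{loc}(U)$. In particular $h(x)=O(|x-x_0|^2)$ at every $x_0\in Z\setminus\Sigma$: the contact angle is zero.*

Since $\partial Z$ is expected to be a curve, it is essential that $\Sigma$ has zero length. A set of finite length could be the whole contact line, with a positive angle all along it.

**Theorem 1.2.** *Assume $\mathcal H^1(Z)>0$. There are a constant $\kappa>0$ and a locally Hölder continuous function $f$ on $U$, equal to $\kappa$ on $Z\cap U$, such that*
$$\Delta h=f\,\chi_{\{h>0\}}\quad\text{in }U.\tag{1.2}$$

The constant $\kappa$ is $W^*$ minus the Lagrange multiplier of the volume constraint. Caffarelli's theory [C] now applies, in its version for positive Hölder right-hand sides [FGS, Theorem 1.1]. It splits $\partial Z\setminus\Sigma$ into two parts.

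- The regular part is relatively open, and is locally a $C^{1,\gamma}$ curve. At its points, $r^{-2}h(x_0+rx)\to\frac\kappa2((x\cdot e)^+)^2$ for a unit vector $e$.
- The singular part lies in countably many $C^1$ curves. At its points, $Z$ has density zero.

The last result shows that contact lines do occur.

**Theorem 1.3.** *If $V$ is large, and $L$ is large depending on $V$, then $Z$ has nonempty interior and the regular part of $\partial Z$ is nonempty.*

### 1.4 Organisation of the paper

Section 2 approximates $h$ by Lipschitz minimisers. Their curvature is bounded on one side, and their traction on the substrate is bounded in $L^2$. Section 3 derives a Korn inequality from the curvature bound alone. Section 4 shows that a flat film with little energy is regular. Section 5 uses the traction and unique continuation to reach this situation at almost every point of the contact line. Section 6 proves the Hölder continuity of the energy density and the three theorems.

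## 2 The Lipschitz approximation

We rename $h_\infty$ the equilibrium profile. Restricting a displacement, or replacing it by $v(x,y-s)$ with $s>0$, gives
$$\mathcal E(g)\le\mathcal E(h)\ \text{ if }g\le h,\qquad \mathcal E(h+s)\le\mathcal E(h)+W^*L^2s.\tag{2.1}$$
By truncating or lifting profiles, we see that $I$ is nondecreasing and $W^*$-Lipschitz. Hence $F(g)+W^*(V-\int g)^+\ge I(V)$ for every profile $g$. Set
$$\pi_k(t)=\tfrac{W^*}2\Big(\sqrt{(V-t)^2+k^{-2}}+V-t\Big),\qquad\Theta(t)=\sqrt{1+t^2}-1,$$
$$F_k(g)=F(g)+\pi_k\Big(\int g\Big)+\int\Theta(g-h_\infty).$$

For $k\ge1$, let $h_k$ minimise $F_k$ among profiles with $|\nabla g|\le k$. It exists by the direct method, since Korn's inequality is uniform in this class. Let $v_k$ be its displacement, and let $\lambda_k=-\pi_k'(\int h_k)\in[0,W^*]$.

We have $F_k(g)\ge I(V)+\int\Theta(g-h_\infty)$. Testing with the minimising sequence that defines $h_\infty$ gives $\min F_k\to I(V)$. Therefore
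$$h_k\to h_\infty\ \text{ in }L^1,\qquad F(h_k)\to I(V).$$

We drop the index $k$ when it is fixed, and write $h,v,S,\Omega,\Gamma$. No constant will depend on $k$. The displacement satisfies
$$\int_\Omega\mathbb C(E^*+e(v)):e(\Phi)=0\quad\text{for all }\Phi\in H^1(S)\text{ vanishing for }y<0.\tag{2.2}$$
Set $a(p)=\nabla A(p)$ and $\Lambda=W^*+2$.

**Lemma 2.1.** *We have $\operatorname{div}a(\nabla h)\ge-\Lambda$. Consequently, for every compactly supported Lipschitz $\phi\ge0$ on $\mathbb R^3$,*
$$\int_\Gamma\phi\,d\mathcal H^2\le\int_S(|\nabla\phi|+\Lambda\phi).\tag{2.3}$$

*Proof.* Let $\tilde A$ agree with $A$ for $|p|\le k$ and have its Hessian between two positive constants. Let $g$ minimise $\int(\tilde A(\nabla g)-\Lambda g)$ over $\{g\in H^1(\mathbb T):g\le h\}$. Then $g$ is the largest function below $h$ with $\operatorname{div}\nabla\tilde A(\nabla g)\ge-\Lambda$.

The constant $\min h$ and the functions $g(\cdot+\xi)-k|\xi|$ are such subsolutions. So $g\ge0$ and $|\nabla g|\le k$. Moreover $\int A(\nabla g)\le\int A(\nabla h)-\Lambda\int(h-g)$. By (2.1), $F_k(g)\le F_k(h)-\int(h-g)$, and so $g=h$.

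The field $(-\nabla h,1)/A(\nabla h)$, taken independent of $y$, has unit length and divergence at most $\Lambda$. It equals the outer normal on $\Gamma$. Testing the differential inequality with $\int_{-\infty}^{h(x)}\phi\,dy$ therefore gives (2.3). $\square$

For $\Lambda r\le1$, (2.3) gives $\mathcal H^2(\Gamma\cap\mathbf B_r(X))\le Cr^2$. It also gives a density estimate, which we state for any set $P$ of finite perimeter. Suppose that $\int_{\partial^*P}\phi\le\int_P(|\nabla\phi|+\Lambda\phi)$ for all Lipschitz $\phi\ge0$ supported in $\mathbf B_r(X)$, where $X$ is a density point of $P$. Then
$$|P\cap\mathbf B_r(X)|\ge cr^3.\tag{2.4}$$
Indeed, if $n(s)=|P\cap\mathbf B_s(X)|$, the perimeter of $P\cap\mathbf B_s(X)$ is at most $2n'+\Lambda n$. The isoperimetric inequality then yields $n'\ge cn^{2/3}$.

**Lemma 2.2.** *For all $s>0$,*
$$\int_{\Omega\cap\{y<s\}}|e(v)|^2\le CL^2s.\tag{2.5}$$
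*Moreover there is $\tau_k\in L^2(\mathbb T;\mathbb R^3)$ such that, for all smooth $\Phi$,*
$$\int_\Omega\mathbb C(E^*+e(v)):e(\Phi)=\int_{\mathbb T}\tau_k\cdot\Phi(\cdot,0),\tag{2.6}$$
*and $\|\tau_k\|^2_{L^2}\le C(W^*-\lambda_k)L^2+o(1)$ as $k\to\infty$.*

*Proof.* The function $v'(x,y)=v(x,y-s)$ is admissible on $S$, with energy at most $\mathcal E(h)+W^*L^2s$. By (2.2), its energy equals $\mathcal E(h)+\int_\Omega W(e(v'-v))$. Since $v'=0$ for $y<s$, we get (2.5).

By (2.2), the left side of (2.6) depends only on $\zeta=\Phi(\cdot,0)$. Call it $\langle\tau_k,\zeta\rangle$. On $S_{h+s}$, use the displacement $v(x,y-s)+\min(y^+,s)\zeta(x)$. As $\sigma^*e_3=0$,
$$\mathcal E(h+s)\le\mathcal E(h)+s\Big(W^*L^2+\int W(\zeta\odot e_3)+\langle\tau_k,\zeta\rangle\Big)+O(s^2),$$
where $\odot$ is the symmetric tensor product. The inequality $F_k(h+s)\ge F_k(h)$ then gives
$$-\langle\tau_k,\zeta\rangle\le C\|\zeta\|_{L^2}^2+(W^*-\lambda_k)L^2+\int\Theta'(h_k-h_\infty).$$
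The last term tends to $0$. Optimising over the multiples of $\zeta$ proves the bound. $\square$

We fix once and for all a subsequence along which $\lambda_k\to\lambda$, $\tau_k\rightharpoonup\tau$ in $L^2$, and $|e(v_k)|^2\chi_{S_{h_k}}dX\rightharpoonup\omega$ as measures. Note that
$$\lambda\le W^*,\qquad\text{and }\tau=0\text{ if }\lambda=W^*.\tag{2.7}$$

## 3 A Korn inequality under a one-sided curvature bound

Call a set *admissible* if it is the subgraph of a Lipschitz function with $\operatorname{div}a(\nabla h)\ge-1$. Our $S$ is admissible when seen at any scale $r\le1/\Lambda$. The estimates of this section do not depend on the Lipschitz constant.

We use two theorems on a bounded connected Lipschitz domain $O\subset\mathbb R^3$. They are applied to functions that are $H^1$ on both sides of a Lipschitz graph, and such functions belong to $GSBD^2(O)$. The jump set of $u$ is $J_u$, and a rigid motion is an affine map $m$ with $e(m)=0$.

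**(K1)** [CCS] For $u\in GSBD^2(O)$, there are a rigid motion $m$ and a set $N$ with $|N|\le C_O\mathcal H^2(J_u)^{3/2}$, such that $\|u-m\|_{L^2(O\setminus N)}\le C_O\|e(u)\|_{L^2(O)}$.

**(K2)** [CC] Suppose $\|e(u_j)\|_{L^2}+\mathcal H^2(J_{u_j})$ is bounded. Along a subsequence, $\{|u_j|\to\infty\}$ has finite perimeter. On its complement, $u_j$ converges a.e. to some $u\in GSBD^2(O)$, and $e(u_j)\rightharpoonup e(u)$. Moreover $\mathcal H^2(J_u)\le\liminf\mathcal H^2(J_{u_j})$.

**Lemma 3.1.** *There is $c_0>0$, and for each $\eta>0$ a constant $C_\eta$, with the following property. Let $S$ be admissible, let $w\in H^1(S\cap\mathbf B_2)$ with $\|e(w)\|_{L^2}\le1$, and let $E\subset S\cap\mathbf B_1$ with $|E|\ge\eta$. Then, for some rigid motion $m$, the set $\{X\in S\cap\mathbf B_2:|w-m|\le C_\eta\}$ has measure at least $c_0$, and meets $E$ in measure at least $1/C_\eta$.*

*Proof.* Take a grid of cubes of side $s$. Among those meeting $\mathbf B_1$, the ones in which $\Gamma=\partial S$ has area above $\epsilon s^2$ have total volume at most $Cs/\epsilon$. If this is at most $\eta/2$, one of the others contains a portion $c\eta s^3$ of $E$. Choose $\epsilon$, then $s$, depending on $\eta$, and apply (K1) to $w\chi_S$ in that cube. We obtain $m$ such that $|w-m|\le M_\eta$ on a subset of $E$ of measure $c_\eta>0$. Subtract $m$.

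If the lemma fails, there are $S_j,w_j$ with this last property and with $|S_j\cap\mathbf B_2\cap\{|w_j|\le j\}|<c_0$. Extend $w_j$ by $je_1$ outside $S_j$. Along a subsequence, $\chi_{S_j}\to\chi_{S_\infty}$ a.e. and $\mathcal H^2|_{\Gamma_j}\rightharpoonup\mu$.

By (K2), $w_j$ converges a.e. on a set $P\subset S_\infty$ of finite perimeter, and $|w_j|\to\infty$ a.e. on $P'=S_\infty\setminus P$. We have $|P\cap\mathbf B_1|\ge c_\eta$. It suffices to show that $|P|\ge2c_0$ for a universal $c_0$.

We first claim that
$$|D\chi_P|+|D\chi_{P'}|\le\mu\quad\text{in }\mathbf B_2.\tag{3.1}$$
Let $N_j(X,\xi)$ be the number of times the segment $[X,X+\xi]$ crosses $\Gamma_j$. For a.e. segment contained in $S_j$,
$$|(w_j(X+\xi)-w_j(X))\cdot\xi|\le|\xi|^2\int_0^1(\chi_{S_j}|e(w_j)|)(X+t\xi)\,dt.$$
The right side is bounded in $L^1(dX\,d\xi)$. The left side tends to infinity in measure on the segments with one end in $P$ and the other in $P'$. Along a subsequence, almost every such segment eventually leaves $S_j$, and so crosses $\Gamma_j$ twice. A segment with exactly one end in $S_\infty$ eventually crosses at least once. Thus
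$$\liminf_j N_j(X,\xi)\ge|\chi_P(X+\xi)-\chi_P(X)|+|\chi_{P'}(X+\xi)-\chi_{P'}(X)|.$$
On the other hand, for a test function $\phi\ge0$,
$$\int\phi\,N_j(\cdot,\xi)=\int_0^1\!\!\int_{\Gamma_j}\phi(X-t\xi)\,|\nu\cdot\xi|\,d\mathcal H^2dt.$$
Integrate over $|\xi|<\delta$, let $j\to\infty$, divide by $\delta^4$, and let $\delta\to0$. This gives (3.1).

Up to a null set, $\partial^*P$ is the union of the set $I_1$ where $P'$ has density $0$ and the set $I_2=\partial^*P\cap\partial^*P'$. Let $\varrho_\epsilon$ be a standard radial mollifier and $u_\epsilon=\chi_P*\varrho_\epsilon$. Apply the limit of (2.3) to $\phi\min(2u_\epsilon,1)$. Since $u_\epsilon\to1/2$ on $\partial^*P$, (3.1) and Fatou's lemma give
$$\int_{I_1}\phi+2\int_{I_2}\phi\le\int_P(|\nabla\phi|+\phi)+\limsup_{\epsilon\to0}2\int\big[(\phi\chi_{S_\infty\cap\{u_\epsilon<1/2\}})*\varrho_\epsilon\big]\,d|D\chi_P|.$$
At a point of $\partial^*P$, the set $\{u_\epsilon<1/2\}$, seen at scale $\epsilon$, converges to the outer half-space. So the bracket tends to $0$ on $I_1$ and to $\phi/2$ on $I_2$. Therefore $\int_{\partial^*P}\phi\le\int_P(|\nabla\phi|+\phi)$. Estimate (2.4), at a density point of $P\cap\mathbf B_1$, concludes the proof. $\square$

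**Lemma 3.2.** *There is $c_1>0$ such that, if $S$ is admissible, $w\in H^1(S\cap Q_1)$ and $|S\cap Q_1\cap\{|w|>M\}|\le c_1$, then*
$$\|w\|_{L^{5/2}(S\cap Q_{1/2})}\le C\big(M+\|e(w)\|_{L^2(S\cap Q_1)}\big).$$

*Proof.* Let $X\in S\cap Q_{1/2}$ be a Lebesgue point of $w$. Set $r_i=2^{-i}$ and
$$K(X)^2=\sup_{r\le1/2}r^{-2}\int_{S\cap\mathbf B_r(X)}|e(w)|^2.$$
Start at an index $n$ so large that $\mathbf B_{r_n}(X)\subset S$, with $P_{n+1}=\mathbf B_{r_{n+1}}(X)$. For $i=n,\dots,1$, apply Lemma 3.1 in $\mathbf B_{r_i}(X)$ with $E=P_{i+1}$ and $\eta=c_0/8$. We obtain rigid motions $m_i$ and sets $P_i\subset S\cap\mathbf B_{r_i}(X)$ such that
$$|P_i|\ge c_0r_i^3/8,\qquad|P_i\cap P_{i+1}|\ge cr_i^3,\qquad|w-m_i|\le Cr_i^{1/2}K(X)\ \text{ on }P_i.$$

An affine map that is bounded on a fixed proportion of a ball is comparably bounded on the whole ball. Hence $|m_i(X)-m_{i+1}(X)|\le Cr_i^{1/2}K(X)$, and $m_n(X)-w(X)\to0$ as $n\to\infty$. With $c_1=c_0/128$ we also get $|m_1(X)|\le C(M+K(X))$. Summing, $|w(X)|\le C(M+K(X))$.

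By Vitali's covering lemma, $|\{K>t\}|\le Ct^{-3}\|e(w)\|^3_{L^2}$. The estimate follows. $\square$

## 4 Regularity of flat films with little energy

For $y_0\ge0$ and $r\le1/\Lambda$, set
$$D(X_0,r)=r^{-2}\int_{S\cap Q_r(X_0)}|e(v)|^2+r.$$
For $E\subset\mathbb R^2$, let $\mathcal C(E)$ be the infimum of the sums of the radii of open discs covering $E$. The boxing inequality [G] and the coarea formula give, for compactly supported Lipschitz $z$,
$$\mathcal C(\{z>t\})\le Ct^{-1}\int|\nabla z|.\tag{4.1}$$
We call $Q_r(X_0)$ *$\varepsilon$-simple* if one of the following holds:

(a) $\mathcal C(\{h<y_0+r\}\cap B_r(x_0))\le\varepsilon r$;

(b) $|h-y_0|\le\varepsilon r$ in $B_r(x_0)$.

**Lemma 4.1.** *There are $\varepsilon,\theta\in(0,1/400)$ such that, if $Q_r(X_0)$ is $\varepsilon$-simple, then:*

*(i) there is a rigid motion $m$, with $m=0$ if $y_0\le r/4$, such that $\int_{S\cap Q_{r/2}(X_0)}|v-m|^2\le Cr^4D(X_0,r)$;*

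*(ii) $D(X_0,\theta r)\le\theta^{1/2}D(X_0,r)$.*

*Proof.* Write $D=D(X_0,r)$ and replace $v$ by $(rD)^{-1/2}v(X_0+r\,\cdot)$. Then $\|e(v)\|_{L^2(S\cap Q_1)}\le1$. The strain $E^*$ is multiplied by $(r/D)^{1/2}\le1$, and the top of the substrate is at height $b=-y_0/r$.

In case (a), $\Gamma\cap Q_1$ and $Q_1\setminus S$ lie in vertical cylinders whose radii add up to at most $2\varepsilon$. Applying (2.3) to a cutoff of each cylinder gives $\mathcal H^2(\Gamma\cap Q_1)\le C\varepsilon$, and we use (K1). In case (b), we use the classical Korn inequality in $B_1\times(-1,-\varepsilon)$.

In both cases, for small $\varepsilon$, there is $m$ such that $w=v-m$ satisfies the hypothesis of Lemma 3.2 with a universal $M$. So $\|w\|_{L^{5/2}(S\cap Q_{1/2})}\le C$. If $b\ge-1/4$, then $v=0$ on a fixed part of $Q_{1/2}$. Hence $m$ is bounded and may be replaced by $0$. This proves (i).

Suppose that (ii) fails for a sequence $\varepsilon_j\to0$, with $\theta$ still to be chosen. We may assume that the same case occurs for all $j$, and that $b_j\to b\in[-\infty,0]$. Let $S_\infty=Q_{1/4}$ in case (a), and $S_\infty=Q_{1/4}\cap\{y<0\}$ in case (b).

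Along a subsequence, $w_j\chi_{S_j}\to w\chi_{S_\infty}$ a.e. in $Q_{1/4}$, the strains converge weakly, and $w\in H^1(S_\infty)$. In case (a) this follows from (K2), since the limit has no jump. In case (b) it follows from Korn's inequality below $\{y=0\}$. By the $L^{5/2}$ bound, the convergence is strong in $L^2$.

The limit vanishes for $y<b$. It solves $\operatorname{div}\mathbb Ce(w)=0$ for $y>b$, with zero traction on $\{y=0\}$ in case (b). The source term disappears because $\sigma^*e_3=0$.

We claim that $|\nabla w|\le C$ in $S_\infty\cap Q_{1/8}$, uniformly in $b$. Horizontal difference quotients, with Korn's inequality on the fixed domain $S_\infty$, bound all horizontal derivatives of $w$ in $H^1_{loc}$. The equation then bounds $\partial_y(\mathbb Ce(w)e_3)$ and its horizontal derivatives in $L^2_{loc}$ above the substrate. In case (b), $\mathbb Ce(w)e_3$ vanishes on the top. In case (a), the vertical sections have length at least $1/8$. So $\mathbb Ce(w)e_3$ and $\nabla_xw$ are bounded, which proves the claim.

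Take $w_0=0$ if $b>-3\theta$, and $w_0=w(0)$ otherwise. Then $|w-w_0|\le C\theta$ in $S_\infty\cap Q_{2\theta}$. Test (2.2) with $\eta^2(w_j-w_0)$, where $\eta$ is a cutoff of $Q_\theta$ in $Q_{2\theta}$. We get
$$\limsup_j\int_{S_j\cap Q_\theta}|e(w_j)|^2\le C\theta^{-2}\int_{S_\infty\cap Q_{2\theta}}|w-w_0|^2+C\theta^3\le C\theta^3.$$
So $D(X_0,\theta r)\le C\theta D(X_0,r)$ for large $j$, a contradiction if $\theta$ is small. $\square$

From now on, *simple* means $\varepsilon$-simple for this $\varepsilon$. To add material to the film, we slide the displacement upwards.

**Lemma 4.2.** *Assume that $Q_r(X_0)$ is simple, or that $y_0=0$. Let $g\ge h$ satisfy $|\nabla g|\le k$ and $S_g\setminus S\subset Q_{r/100}(X_0)$. Then*
$$\int\big(A(\nabla h)-A(\nabla g)\big)\le Cr^2D(X_0,r).$$

*Proof.* Let $m$ be given by Lemma 4.1, or $m=0$ if $y_0=0$, and let $w=v-m$. In both cases $\int_{S\cap Q_{r/2}}|w_3|^2\le Cr^4D$. When $y_0=0$, this follows by integrating $\partial_yv_3=e(v)_{33}$ along vertical lines.

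Take $\varphi\ge0$, supported in $Q_{r/4}$ and equal to $r/40$ on $Q_{r/100}$, with $|\nabla\varphi|\le1/2$ and $|D^2\varphi|\le C/r$. The map $\Psi(X)=X-\varphi(X)e_3$ sends $S_g$ into $S$. Set $v'=m+D\Psi^T(w\circ\Psi)$. This function vanishes in the substrate and equals $v$ outside $Q_{r/4}$. Its strain is
$$e(v')=D\Psi^T(e(v)\circ\Psi)D\Psi-(w_3\circ\Psi)D^2\varphi.$$
Hence $\mathcal E(g)\le\mathcal E(h)+Cr^2D$. The other terms of $F_k$, apart from the area, increase by at most $Cr^3$. We conclude from $F_k(h)\le F_k(g)$. $\square$

The next lemma excludes thin needles of void, whatever their depth.

**Lemma 4.3.** *There is $\varepsilon_1>0$ with the following property. Let $r\le\varepsilon_1$, and assume that*
$$\mathcal C\big(\{h<y_1+r\}\cap B_{3r}(x_0)\big)\le\varepsilon_1r.$$
*Assume also that $D(X,r)\le\varepsilon_1$ at all $X\in\Gamma$ with $x\in B_{2r}(x_0)$ and $y\le y_1$. Then $h>y_1$ in $B_r(x_0)$.*

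*Proof.* Cover the above set by discs $B_{\rho_i}(x_i)$ with $\sum\rho_i\le2\varepsilon_1r$. Let $I_i$ be the open interval with centre $|x_i-x_0|$ and length $4\rho_i$. By the weak $(1,1)$ maximal inequality, there is $\rho\in(r,2r)$ such that
$$\sum_i|I_i\cap(\rho-t,\rho+t)|\le C\varepsilon_1t\quad\text{for all }t>0.\tag{4.2}$$
For small $\varepsilon_1$, this implies that $\rho$ lies in no $I_i$. So the $i$-th disc is at distance at least $\rho_i$ from the boundary of $B=B_\rho(x_0)$. In particular $h\ge y_1+r$ on $\partial B$.

Suppose that $y^*=h(x^*)=\min_{\bar B}h\le y_1$. Set $X^*=(x^*,y^*)$ and, for $t\le r$,
$$E_t=\{h<y^*+t\}\cap B_t(x^*).$$
A covering disc outside $B$ that meets $B_t(x^*)$ has $I_i\subset(\rho-4t,\rho+4t)$. So (4.2) gives $\mathcal C(E_t\setminus B)\le C\varepsilon_1t$.

We prove by induction, for $t=\theta^jr$, that
$$\mathcal C(E_t)\le\varepsilon t,\qquad D(X^*,t)\le\theta^{j/2}\varepsilon_1.$$
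This holds for $j=0$. If it holds at $t$, then $Q_t(X^*)$ is simple, and Lemma 4.1 propagates the bound on $D$.

Choose $t'\in(t/200,t/100)$ such that $\partial B_{t'}(x^*)$ misses $E_t$. Let $z=(y^*+t/100-h)^+$ in $B\cap B_{t'}(x^*)$, and $z=0$ elsewhere. This function is Lipschitz. Since $h\ge y^*$ in $B$, Lemma 4.2 applies to $g=h+z$ and gives
$$\int(A(\nabla z)-1)\le Ct^2D(X^*,t).$$
Hence $\int|\nabla z|\le Ct^2D(X^*,t)^{1/2}$. As $z>t/200$ on $E_{\theta t}\cap B$, (4.1) yields
$$\mathcal C(E_{\theta t}\cap B)\le Ct\,D(X^*,t)^{1/2}.\tag{4.3}$$
For small $\varepsilon_1$, this closes the induction.

For small $t$, however, $E_{\theta t}\cap B$ contains $B_{\theta t/k}(x^*)$. Since $k$ is fixed and $D(X^*,t)\to0$, this contradicts (4.3). $\square$

**Lemma 4.4.** *There are $\delta_0>0$ and a power $\vartheta$ of $\theta$ with the following property. Let $X_0\in\Gamma$ and $\delta\le\delta_0$. Let $\ell$ be affine, with $|\nabla\ell|\le\varepsilon/2$. If*
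$$|h-\ell|\le\delta r\ \text{ in }B_r(x_0),\qquad D(X_0,r)\le\delta^{10},$$
*then these two inequalities hold with $(\delta/2,\vartheta r,\ell')$ in place of $(\delta,r,\ell)$, for an affine $\ell'$ with $|\nabla\ell'-\nabla\ell|\le C\delta$.*

*Proof.* If $\delta_0\le\varepsilon\vartheta/4$, the cylinders $Q_s(X_0)$ with $\vartheta r\le s\le r$ are simple. The new bound on $D$ follows from Lemma 4.1, provided $\vartheta^{1/2}\le2^{-10}$.

Rescale lengths so that $x_0=0$ and $r=200$. Then $\operatorname{div}a(\nabla h)\ge-C\delta^{10}$. Let $p=\nabla\ell$ and $\gamma(t)=\min(t^2,t)$. For all $q$,
$$(a(q)-a(p))\cdot(q-p)\ge c\gamma(|q-p|)\ge c'|a(q)-a(p)|^2.$$
Testing with $\eta^2(h-\ell+200\delta)$, for a cutoff $\eta$, gives $\int_{B_1}\gamma(|\nabla h-p|)\le C\delta^2$. The same bound holds on some circle $\partial B_\rho$ with $\rho\in(1/2,1)$. On that circle, the bounded function $w=(h-\ell)/\delta$ therefore satisfies
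$$|w(x)-w(x')|\le C|x-x'|^{1/2}+C\delta.$$

Mollify $w$ along the circle at scale $s=\delta^{1/10}$. Let $u$ solve $Da(p):D^2u=0$ in $B_\rho$ with these boundary values. Then $|u|\le C$ and $\|u\|_{C^2}\le Cs^{-3}$, while $|u-w|\le Cs^{1/2}$ on the circle. Set
$$\psi_\pm=\ell+\delta u\pm\delta s^{1/2}(C_1-|x|^2).$$
For large $C_1$ we have $\psi_-<h<\psi_+$ on $\partial B_\rho$. For small $\delta$ we have $|\nabla\psi_\pm|\le1$ and
$$\mp\operatorname{div}a(\nabla\psi_\pm)\ge c\delta s^{1/2}-C\delta^2s^{-6}\ge c'\delta^{21/20}.$$
The comparison principle gives $h\le\psi_+$ in $B_\rho$.

Let $z=(\psi_--h)^+$ in $B_\rho$, extended by $0$. Convexity of $A$, the sign of $\operatorname{div}a(\nabla\psi_-)$, and Lemma 4.2 give
$$c\int\gamma(|\nabla z|)\le\int\big(A(\nabla h)-A(\nabla(h+z))\big)\le C\delta^{10}.$$
Thus $\int|\nabla z|\le C\delta^5$, and $\mathcal C(\{z>\delta^2\})\le C\delta^3$.

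For $x_1\in B_{1/4}$, apply Lemma 4.3 at $x_1$, with radius $\delta^2$ and $y_1=\psi_-(x_1)-5\delta^2$. The set in its first hypothesis lies in $\{z>\delta^2\}$, and the relevant values of $D$ are at most $C\delta^6$. So $h(x_1)>\psi_-(x_1)-5\delta^2$.

We have shown that $|h-\ell-\delta u|\le C\delta^{21/20}$ in $B_{1/4}$. Take $\ell'=\ell+\delta(u(0)+\nabla u(0)\cdot x)$. By the interior estimates for $u$, it suffices to choose $\vartheta$ small, and then $\delta_0$ small. $\square$

Call a disc $B_r(x_0)$ *good* for the index $k$ if
$$h_k\le\delta_1r\ \text{ in }B_r(x_0),\qquad D((x_0,0),r)\le\delta_1.$$
Fix $\delta_1$ small. We may then iterate Lemma 4.4 at every point of $\Gamma$ above $B_{r/2}(x_0)$, starting at radius $r/4$ with a constant $\ell$. The slopes stay below $\varepsilon/2$, because their increments are summable. With $\vartheta^\alpha=1/2$, we obtain in every good disc
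$$|\nabla h|\le\tfrac12,\qquad[\nabla h]_{C^\alpha}\le Cr^{-\alpha}\quad\text{in }B_{r/2}(x_0).\tag{4.4}$$

## 5 Almost every contact point is flat

**Proposition 5.1.** *$\mathcal H^1$-almost every $x_0\in Z$ is the centre of a disc that is good for infinitely many $k$.*

*Proof.* **Step 1: choice of the point.** We claim that $\mathcal H^1$-almost every $x_0$ satisfies
$$\liminf_{r\to0}r^{-2}\omega\big(\bar Q_r(x_0,0)\big)<\infty,\qquad\lim_{r\to0}r^{-1}\int_{B_r(x_0)}|\tau|^2=0.\tag{5.1}$$
The second property holds because $|\tau|^2\in L^1$; see [EG, §2.4.3].

For the first, consider the set where $\omega(\bar Q_r(x,0))>Mr^2$ for all $r<r_0$. By (2.5), a $3r$-separated subset has at most $CL^2/(Mr)$ points. So this set has length at most $CL^2/M$. Let $r_0\to0$, and then $M\to\infty$.

Let $x_0\in Z$ satisfy (5.1), and suppose that each disc centred at $x_0$ is good for only finitely many $k$. Take $r_j\to0$ realising the lower limit in (5.1). For indices $k_j$, define
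$$H_j(x)=r_j^{-1}h_{k_j}(x_0+r_jx),\qquad w_j(X)=r_j^{-1/2}v_{k_j}((x_0,0)+r_jX).$$
Let $S_j$ be the subgraph of $H_j$. The rescaled flat strain is $r_j^{1/2}E^*\to0$, and the rescaled traction is $r_j^{1/2}\tau_{k_j}(x_0+r_j\cdot)$. We can choose $k_j$ so large that:

- $\|e(w_j)\|_{L^2(S_j\cap Q_1)}$ is bounded;
- the rescaled tractions tend to $0$ in $H^{-1}(B_1)$;
- $\inf_{B_{1/j}}H_j\le1/j$;
- none of the discs $B_{r_j/i}(x_0)$, $1\le i\le j$, is good for $k_j$.

The rescaling leaves $D$ unchanged, except that its last term now tends to $0$.

**Step 2: solid columns.** By (2.3), $\tilde H_j=\min(H_j,1)$ is bounded in $BV(B_1)$. Along a subsequence, $\tilde H_j\to H$ in $L^1$ and
$$\Big(|\nabla\tilde H_j|+\int_0^{\tilde H_j}|e(w_j)|^2dy\Big)dx\rightharpoonup\mu.$$
Almost every $x\in B_1$ is a Lebesgue point of $H$ and satisfies $\mu(\bar B_s(x))\le Ks^2$ for small $s$, with some $K=K(x)$. Fix such an $x$, and $0<y_1<H(x)$. We claim that $H_j>y_1$ in a fixed disc around $x$, for all large $j$.

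Take $y_1<y_2<y_3<H(x)$. Apply (4.1) to $\eta(y_3-H_j)^+$, where $\eta$ is a cutoff of $B_s(x)$ in $B_{2s}(x)$. We get
$$\limsup_j\mathcal C\big(\{H_j<y_2\}\cap B_s(x)\big)=o(s)\quad\text{as }s\to0.\tag{5.2}$$
Let $X$ be a point of the graph above $B_{s/2}(x)$, of height at most $y_1$. For small $s$ and large $j$, we have $D(X,s/2)\le4K+1$.

Fix $n\ge1$ with $\theta^{n/2}(4K+1)\le\varepsilon_1$, and set $r=\theta^ns/2$. Choose $s$ so small that the left side of (5.2) is less than $\min(\varepsilon,\varepsilon_1)r$. For large $j$, the cylinders $Q_t(X)$ with $r\le t\le s/2$ are then simple. Lemma 4.1 gives $D(X,r)\le\varepsilon_1$, and Lemma 4.3 gives $H_j>y_1$ in $B_r(x)$. This proves the claim.

**Step 3: the energy vanishes.** In the column $B_r(x)\times(-1,y_1)$, the $w_j$ are bounded in $H^1$, by Korn's inequality. Let $w$ be a weak limit. The tractions tend to $0$, so (2.6) shows that $\operatorname{div}\mathbb Ce(w)=0$ in the whole column, across $\{y=0\}$. Hence $w$ is real-analytic. It vanishes for $y<0$, so it vanishes identically.

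These columns cover almost all of $\{0<y<H\}$. Therefore $w_j\chi_{S_j}\to0$ in measure in $Q_1$. By Lemma 3.2, the convergence holds in $L^2(Q_{1/2})$. Testing (2.2) with $\eta^2w_j$, for a cutoff $\eta$, we obtain
$$\int_{S_j\cap Q_{1/4}}|e(w_j)|^2\to0.\tag{5.3}$$

**Step 4: flatness.** Let $s=2/i$ with $i$ a large integer. Let $\psi$ equal $s$ in $B_s$, vanish outside $B_{\sqrt s}$, and be affine in $\log|x|$ in between. Then $|\nabla\psi|\le1$ and $\int|\nabla\psi|^2\le Cs^2/|\log s|$.

Apply Lemma 4.2 in $Q_{1/4}$ to $g=\max(H_j,\psi)$. By (5.3), for large $j$,
$$\int_{\{H_j<\psi\}}(A(\nabla H_j)-1)\le Cs^2/|\log s|.$$
Let $z_j=\min(H_j,s)$, and let $c_j$ be its mean over $B_s$. Then
$$\int_{B_s}|\nabla z_j|+s^{-1}\int_{B_s}|z_j-c_j|\le Cs^2|\log s|^{-1/2}.$$

Fix a small $\delta>0$, and suppose $c_j\ge\delta s$. Apply (4.1) to a cutoff times $(\delta s-H_j)^+$. This gives
$$\mathcal C\big(\{H_j<\delta s/2\}\cap B_{s/2}\big)\le C\delta^{-1}s|\log s|^{-1/2}.$$
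For $s$ small depending on $\delta$, and $j$ large, Lemma 4.3 applies with radius $\delta s/100$ and $y_1=\delta s/4$. It contradicts $\inf_{B_{1/j}}H_j\le1/j$.

So $c_j<\delta s$ for large $j$, and the film has volume at most $\pi\delta s^3$ in $Q_s$. If $H_j(x)>\delta_1s/2$ for some $x\in B_{s/2}$, then (2.4) at $(x,\delta_1s/2)$ bounds this volume below by $c\delta_1^3s^3$. This is impossible for small $\delta$.

Together with (5.3), this shows that $B_{r_j/i}(x_0)$ is good for $k_j$ when $j$ is large. That contradicts the choice of $k_j$. $\square$

## 6 Hölder continuity of the energy density up to the contact line

We now rescale the film at its own thickness. Let $B_r(x_0)$ be a good disc, and let $\beta=\alpha/(1+\alpha)$. In this section, constants may also depend on $r$.

**Lemma 6.1.** *There is $t_0>0$ such that, if $x_1\in B_{r/4}(x_0)$ and $0<t=h(x_1)\le t_0$, then*
$$|\nabla v|+t^\alpha[\nabla v]_{C^\alpha}\le Ct^\beta\quad\text{in }\Omega\cap(B_{t/2}(x_1)\times\mathbb R).$$

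*Proof.* Let $R=t^{1-\beta}$. From $h\ge0$ and (4.4), we get $|\nabla h|\le Ct^\beta$ and $h\le Ct$ in $B_R(x_1)$.

Let $\chi(x)=\eta(x)e^{-\gamma|x-x_1|/t}$, where $\eta$ is a cutoff of $B_{R/2}(x_1)$ in $B_R(x_1)$ and $\gamma$ is a small constant. Set $w=\chi v$. Korn's inequality on a Lipschitz subgraph [N], and integration along vertical lines, give
$$\|\nabla w\|_{L^2(S)}\le C\|e(w)\|_{L^2(S)},\qquad t^{-1}\|w\|_{L^2(S)}+t^{-1/2}\|w\|_{L^2(\Gamma)}\le C\|\nabla w\|_{L^2(S)}.$$
Testing (2.2) with $\chi^2v$ yields
$$2\int_SW(e(w))=2\int_SW(v\odot\nabla\chi)-\int_\Gamma\chi\,\sigma^*\nu\cdot w.$$

The first term on the right is at most $C\gamma^2\|\nabla w\|^2_{L^2}$, plus a contribution from $\nabla\eta$. Since $R/t=t^{-\beta}$, and $v$ is bounded in $L^2(S\cap Q_{r/2}(x_0,0))$, that contribution is $O(t^{10})$. As $\sigma^*e_3=0$, we have $|\sigma^*\nu|\le Ct^\beta$ on the support of $\chi$. So the second term is at most $Ct^{\beta+3/2}\|\nabla w\|_{L^2}$. For small $\gamma$, we conclude that
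$$\|\nabla w\|_{L^2}^2\le Ct^{3+2\beta}.$$

Above $B_t(x_1)$, the function $t^{-1}v((x_1,0)+t\,\cdot)$ is defined on a uniformly $C^{1,\alpha}$ strip of thickness between $1/2$ and $2$. Its $H^1$ norm is $O(t^\beta)$. It solves the homogeneous system, vanishes on the bottom, and has traction $-\sigma^*\nu$ on the top. This traction is $O(t^\beta)$ in $C^\alpha$. The Schauder estimates conclude the proof. $\square$

Define
$$G_k(x)=W\big(E^*+e(v_k)(x,h_k(x))\big)\ \text{ if }h_k(x)>0,\qquad G_k(x)=W^*\ \text{ otherwise.}$$

**Lemma 6.2.** *Let $B_r(x_0)$ be good for infinitely many $k$. Let $O\subset B_{r/4}(x_0)$ be a disc on whose closure $h_\infty<t_0$. Then there is $G\in C^\beta(O)$, with $|G-W^*|\le Ch_\infty^\beta$, such that*
$$\operatorname{div}a(\nabla h_\infty)=(G-\lambda)\chi_{\{h_\infty>0\}}\quad\text{in }O.\tag{6.1}$$

*Proof.* By (4.4), $h_k\to h_\infty$ in $C^1(\bar O)$ along these indices. Lemma 6.1 gives $|G_k-W^*|\le Ch_k^\beta$.

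Let $x,x'\in O$ with $t=h_k(x)\ge h_k(x')$. If $|x-x'|<t/2$, then $|G_k(x)-G_k(x')|\le Ct^{\beta-\alpha}|x-x'|^\alpha$. Otherwise this difference is at most $Ct^\beta$. In both cases it is at most $C|x-x'|^\beta$. So a subsequence of $G_k$ converges uniformly to some $G\in C^\beta$.

The slope constraint is inactive in $O$, so $h_k+s\zeta$ is a competitor for small $s$ as long as it is nonnegative. Above $O$, the function $v_k$ is uniformly Lipschitz, and it has a Lipschitz extension beyond the graph. Using this extension with $\zeta\ge0$ gives $\operatorname{div}a(\nabla h_k)\le C$ in $O$.

Above $\{h_k>0\}$, the function $v_k$ has a $C^{1,\alpha}$ extension. For $\zeta$ supported there and both signs of $s$, we get
$$\mathcal E(h_k+s\zeta)\le\mathcal E(h_k)+s\int G_k\zeta+o(s).\tag{6.2}$$
Hence $\operatorname{div}a(\nabla h_k)=G_k-\lambda_k+\Theta'(h_k-h_\infty)$ in $O\cap\{h_k>0\}$.

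In the limit, (6.1) holds in $\{h_\infty>0\}$. With Lemma 2.1, we also have $|\operatorname{div}a(\nabla h_\infty)|\le C$ in $O$. So $h_\infty\in W^{2,2}_{loc}(O)$, and $D^2h_\infty=0$ a.e. on $\{h_\infty=0\}$. This proves (6.1). $\square$

We return to the notation $h$ for the equilibrium profile.

**Proof of Theorem 1.1.** Each point $x_0$ given by Proposition 5.1 is the centre of a disc $O$ as in Lemma 6.2. Let $U$ be the union of the concentric discs of one tenth the radius, and let $\Sigma=Z\setminus U$. This set is closed and has zero length.

Let $d(x)=\operatorname{dist}(x,Z)$. Harnack's inequality for (6.1) gives $h\le Cd^2$ in each of the smaller discs. The interior Schauder estimates in $B_{d(x)}(x)$ then give
$$d^{-1}|\nabla h|+|D^2h|+d^\beta[D^2h]_{C^\beta}\le C\quad\text{in }B_{d(x)/2}(x).\tag{6.3}$$
So $h\in C^{1,1}_{loc}(U)$. $\square$

**Proof of Theorem 1.2.** Equation (6.1) is (1.2) with
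$$f=(G-\lambda)A(\nabla h)+\frac{D^2h\,\nabla h\cdot\nabla h}{1+|\nabla h|^2}.$$
By (6.3), the last term is $O(d^2)$ and locally $C^\beta$ in $U$. So $f$ is locally Hölder continuous, and equals $\kappa=W^*-\lambda\ge0$ on $Z\cap U$.

Suppose that $\kappa=0$. Then $\tau=0$ by (2.7). Above $O\cap\{h>0\}$, the limit of the $v_k$ solves the homogeneous system across $\{y=0\}$. As in Step 3 of Proposition 5.1, it vanishes identically. So $G=W^*=\lambda$ and $\operatorname{div}a(\nabla h)=0$ in $O$. Since $h(x_0)=0$, Harnack's inequality gives $h=0$ in $O$.

Thus $Z\setminus\Sigma$ is both open and closed in $\mathbb T\setminus\Sigma$. It is nonempty because $\mathcal H^1(Z)>0$, and $\mathbb T\setminus\Sigma$ is connected because $\mathcal H^1(\Sigma)=0$. Hence $h=0$ a.e., which contradicts $V>0$. $\square$

**Proof of Theorem 1.3.** Let $J(V)=I(V)-L^2$. Consider a pyramid of volume $V\ge1$ whose square base has side $b=V^{1/4}<L$ and centre $X_c$. With the displacement $-\min(y^+/b,1)E^*(X-X_c)$, it gives
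$$J(V)\le CV^{3/4}.$$

Next, for $0\le s\le1$ and every $V'>0$,
$$J((1+s)V')\le(1+Cs)J(V').\tag{6.4}$$
To see this, replace a profile $g$ by $(1+s)g$, and let $M=\operatorname{diag}(1,1,(1+s)^{-1})$. There is a vector $\xi$ with $ME^*M-E^*=\xi\odot e_3$. The displacement $y^+\xi+Mv(MX)$ has total strain $M(E^*+e(v))(MX)M$ in the film. Since also $A((1+s)p)-1\le(1+s)^2(A(p)-1)$, we get (6.4).

Fix $r=\delta_1/2$. The volume and the elastic energy of the $h_k$ are at most $CV$. So, for infinitely many $k$, some fixed disc $B_{2r}(x_0)$ carries at most $CV/L^2$ of each. For large $L$, (2.4) shows that $B_r(x_0)$ is good for these $k$, and that $\sup_{B_r(x_0)}h$ is as small as we wish. Lemma 6.2 then applies in $O=B_{r/4}(x_0)$, with $G\ge3W^*/4$.

Suppose that $h(x_1)>0$ for some $x_1\in B_{r/8}(x_0)$. Take $\zeta$ supported near $x_1$ with $\int\zeta=1$. The remainder in (6.2) is uniform in $k$, so the profiles $h_k-s\zeta$ give
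$$J(V-s)\le J(V)-\lambda s+o(s).$$
With (6.4), this implies $\lambda\le CJ(V)/V\le CV^{-1/4}$. For large $V$ we have $\lambda\le W^*/2$, and so $\operatorname{div}a(\nabla h)\ge W^*/4$ in $O\cap\{h>0\}$.

The function $h-\frac{W^*}{32}|x-x_1|^2$ is positive at $x_1$, and it cannot have a positive interior maximum in $B_{r/8}(x_1)$. Hence $\sup_Oh\ge cr^2$, which is false for large $L$. Therefore $B_{r/8}(x_0)\subset Z$.

Finally, since $\mathbb T\setminus\Sigma$ is connected and $h\not\equiv0$, the interior of $Z$ has a boundary point in $U$. Centre a disc at a nearby interior point of $Z$, and enlarge it until it touches $\partial Z$. The touching point lies in $U$, and $Z$ has positive density there. It is therefore a regular point. $\square$
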